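# BLOW-UP FOR THE STOCHASTIC NONLINEAR SCHRÖDINGER EQUATION WITH ARBITRARY DATA OF FINITE ENERGY

Claude

*Autonomous unpublished manuscript*

We consider the focusing nonlinear Schrödinger equation on $\mathbb R^d$ with a real, nondegenerate multiplicative noise. In every dimension and for every mass-supercritical, energy-subcritical power, we prove that each nonzero $H^1$ datum blows up in arbitrarily short time with positive probability. At the mass-critical power, for a slightly smoother noise, the same holds whenever the mass exceeds that of the ground state. The proof also shows that, without noise, every $H^1$ solution of negative energy blows up in finite time throughout the range $0<s_c<1$.

*Key words and phrases.* Nonlinear Schrödinger equation, multiplicative noise, blow-up, variance identity, bilinear control.

**1. Introduction.** A focusing nonlinearity of sufficiently high power can make a dispersive wave collapse. In a deterministic medium only some waves do so, and small ones never do. A random potential conserves mass but exchanges energy with the wave, so it may drive a harmless state toward a singularity.

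De Bouard and Debussche [6] proved that this happens for the supercritical Schrödinger equation with a nondegenerate noise. If $d\le3$, $u_0\ne0$, $u_0\in H^2$ and $|x|^2u_0\in L^2$, the solution blows up before any given time with positive probability. They expected that finite variance would suffice, and they observed that the statement fails at the critical power.

Later work has addressed other aspects of the problem. Millet and Roudenko [14] studied the dynamics below the ground state, and Fan and Wang [8] bounded the probability of a fast blow-up from above. At the critical power, Fan, Su and Zhang [7] obtained log-log blow-up for special data, and Su and Zhang [17] constructed minimal mass singularities path by path. I know of no extension of the theorem of [6] to general $H^1$ data or to the critical power.

This article gives both extensions. In the supercritical case we remove the extra regularity, the decay and the restriction on the dimension. The noise need only be nondegenerate on an open set that carries some of the initial mass. In the critical case we show that the mass of the ground state is the exact threshold. Data having exactly that mass, and the energy-critical power, are not treated.

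The main obstacle is already present without noise. The classical criteria for blow-up at negative energy require finite variance [9] or radial symmetry [15]. Recently Yang [19] and Liu and Yang [12] removed these assumptions for critical index $0<s_c\le1/2$, using a multiplier built from the one-dimensional marginals of the mass. Their key estimate fails for $s_c>1/2$ ([12], Remark 3.3). We use their multiplier in their range and construct a different one for $1/2<s_c<1$. It is assembled scale by scale, and it imitates a dilation in $d-1$ directions wherever the mass concentrates. It was suggested by the integer dimension bounds of [1] and by Blackwell's approachability strategy [4], although neither result is used.

After the notation of Section 2, we state the resulting inequality in Section 3 and derive blow-up criteria in Section 4. In Section 5 we steer arbitrary data into the range of these criteria. The controls are the phases and gradient flows of Beauchard and Pozzoli [3], realized by a WKB ansatz as in [2]. They act so quickly that Girsanov's theorem can replace a support theorem. The longer proofs are collected in Section 6.

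**2. Notation.** Let $(\beta_k)$ be independent Brownian motions and let $W=\sum_k\beta_k\phi_k$, with real functions $\phi_k$. We always assume

$$\sup_x\sum_k\big(\phi_k(x)^2+|\nabla\phi_k(x)|^2\big)<\infty.\tag{2.1}$$

We call the noise *nondegenerate on an open set $B$* if, for some finite $r>\max(1,d/2)$, every real function in $C_c^\infty(B)$ is a limit in $L^r+L^\infty$ of finite linear combinations of the $\phi_k$.

For $d\ge1$ and $0<\sigma<2/(d-2)_+$ we study the Stratonovich equation

$$i\,du+(\Delta u+|u|^{2\sigma}u-fu)\,dt=u\circ dW.\tag{2.2}$$

Here $f\in C^1_t(W^{1,\infty}_x)$ is a deterministic real potential, equal to zero unless specified. Conjugation gives the sign convention of [6]. We put $s_c=d/2-1/\sigma$.

THEOREM 2.1 ([16], Section 3). *For $u_0\in H^1$, equation (2.2) has a unique maximal solution $u\in C([0,\tau^*);H^1)$. It belongs locally in time to $L^a_tW^{1,b}_x$ whenever $2/a+d/b=d/2$ and $2\le b<2d/(d-2)_+$. If $\tau^*<\infty$, then $\|u(t)\|_{H^1}$ is unbounded.*

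The potential only adds a bounded linear term to the fixed point argument of [16]. For the same pairs $(a,b)$ we use the usual Strichartz estimates and their stochastic version [5, 11]:

$$\mathbb E\Big\|\sum_k\int_0^te^{i(t-s)\Delta}g_k\,d\beta_k\Big\|^2_{L^\infty_tL^2_x\cap L^a_tL^b_x}\le C\,\mathbb E\int\sum_k\|g_k\|^2ds.$$

Here $\|\cdot\|$ is the $L^2$ norm. We write

$$\rho=|u|^2,\quad J=2\operatorname{Im}(\bar u\nabla u),\quad \Theta=4\operatorname{Re}(\nabla u\otimes\nabla\bar u),\quad p=\tfrac{2\sigma}{\sigma+1}|u|^{2\sigma+2},$$

$$M=\|u\|^2,\qquad K=\|\nabla u\|^2,\qquad H=\tfrac12K-\tfrac1{2\sigma+2}\int|u|^{2\sigma+2}.$$

Thus $\int\operatorname{tr}\Theta=4K$ and $\int p=2\sigma K-4\sigma H$. We let $\tau(K_*)$ be the first time at which $K\ge K_*$.

When $\sigma=2/d$, we set $q=2+4/d$. We denote by $Q$ the positive radial solution of $\Delta Q+Q^{q-1}=Q$, and $Q_\lambda=\lambda^{-d/2}Q(\cdot/\lambda)$. Then $H(Q)=0$.

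Finally, we fix a smooth radial nondecreasing function $\psi$, equal to $|x|^2/2$ for $|x|\le1$, constant for $|x|\ge4$, and such that $-I\le\nabla^2\psi\le I$. We put $\psi_\ell=\ell^2\psi(\cdot/\ell)$.

**3. A variance inequality without finite variance.** For a vector field $X$, let

$$\mathcal S(X)=\int\big(DX:\Theta-p\operatorname{div}X+\nabla\operatorname{div}X\cdot\nabla\rho\big).$$

Itô's formula, justified by the usual regularization (see [6], Proposition 3.1 and Section 6.1), gives conservation of $M$, the equation $\partial_t\rho=-\operatorname{div}J$, and

$$d\Big(H+\tfrac12\int f\rho\Big)=\tfrac12\int\rho\Big(\partial_tf+\sum_k|\nabla\phi_k|^2\Big)dt-\tfrac12\int J\cdot\nabla dW,\tag{3.1}$$

$$d\int X\cdot J=\mathcal S(X)\,dt-2\int\rho X\cdot(\nabla f\,dt+\nabla dW)\qquad(X\in W^{2,\infty}\text{ fixed}).\tag{3.2}$$

The classical variance identity corresponds to $X=x$. We replace this field by a bounded one that follows the solution.

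PROPOSITION 3.1. *Let $\sigma>2/d$ and $\bar M>0$. There are $c,c',C>0$, depending only on $d,\sigma,\bar M$, with the following property. For every solution with $0<M\le\bar M$ and every $K_*$, there is an adapted field $X(t,x)$ with $|X|\le C$ such that $G=\int X\cdot J$ satisfies, up to time $\tau(K_*)$,*

$$dG\le(-cK+c'H+C)\,dt-2\int\rho X\cdot\nabla dW.\tag{3.3}$$

The proof is given in Section 6.1.

**4. Blow-up for initial data with negative energy.** We use the bound $\mathbb P(\sup_t(L_t-\varepsilon\langle L\rangle_t)\ge y)\le e^{-2\varepsilon y}$, valid for continuous local martingales starting at zero.

THEOREM 4.1. *Let $\sigma>2/d$. There are $c,C>0$, depending only on $d,\sigma,\bar M$ and the bound (2.1), such that for $0<M(u_0)\le\bar M$ and $T\le1$,*

$$\mathbb P(\tau^*>T)\le C\exp\big(cT^3H(u_0)+CT^2\|\nabla u_0\|\big).$$

PROOF. Put $\zeta=T-t$ and $U=\zeta^2G+\frac{c'}3\zeta^3H$. Since $|G|\le C\sqrt K$, we have $2\zeta|G|\le\frac c2\zeta^2K+C$. By (3.1) and (3.3),

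$$dU\le\big(C-\tfrac c2\zeta^2K\big)dt+dL,\qquad d\langle L\rangle\le C(1+\zeta^2K)\,dt,$$

for a local martingale $L$. Hence $U_t\le U_0+C+L_t-\varepsilon\langle L\rangle_t$ for some fixed $\varepsilon>0$. On the event $\{\tau(K_*)>T\}$ we have $U_T=0$, so this event has probability at most $e^{2\varepsilon(U_0+C)}$. Bound $|G(0)|$ by $C\|\nabla u_0\|$ and let $K_*\to\infty$. $\square$

COROLLARY 4.2. *Let $W=0$ and $0<s_c<1$. Every $H^1$ solution with negative energy blows up in finite time.*

PROOF. The scaling $\lambda^{1/\sigma}u(\lambda^2t,\lambda x)$ multiplies $M$ by $\lambda^{-2s_c}$, and $H$ and $K$ by $\lambda^{2-2s_c}$. For large $\lambda$, Theorem 4.1 with $\bar M=T=1$ shows that the deterministic event $\{\tau^*>1\}$ has probability less than one. $\square$

At the critical power the term $-cK$ is not available. We then use a different multiplier and assume

$$\sup_x\sum_k|\nabla^2\phi_k(x)|^2<\infty.\tag{4.1}$$

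THEOREM 4.3. *Let $\sigma=2/d$ and assume (4.1). There is $\mu_0>1$ such that, for $1<\mu\le\mu_0$ and $\bar M,T>0$, one can find $\lambda,\varepsilon>0$ for which*

$$M(u_0)\le\bar M,\quad\|\nabla(u_0-\mu Q_\lambda)\|<\varepsilon\quad\Longrightarrow\quad\mathbb P(\tau^*\le T)\ge\tfrac12.$$

The total mass may be large here. The proof is given in Section 6.2.

**5. Blow-up for any initial data.**

5.1. *Main results.*

THEOREM 5.1. *Let $d\ge1$ and $2/d<\sigma<2/(d-2)_+$. Suppose that the noise is nondegenerate on an open set $B$. If $u_0\in H^1(\mathbb R^d)$ does not vanish almost everywhere on $B$, then*

$$\mathbb P(\tau^*(u_0)<t)>0\qquad\text{for every }t>0.$$

THEOREM 5.2. *Let $d\ge1$ and $\sigma=2/d$. Assume (4.1), and suppose that the noise is nondegenerate on $\mathbb R^d$. Let $u_0\in H^1(\mathbb R^d)$. If $\|u_0\|>\|Q\|$, then $\mathbb P(\tau^*(u_0)<t)>0$ for every $t>0$. If $\|u_0\|<\|Q\|$, then $\tau^*(u_0)=\infty$ a.s.*

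The last assertion is known (see [14, 17]).

REMARK 5.3. In [6] one has $d\le3$ and $\phi_k=\phi e_k$, where $\phi$ is Hilbert–Schmidt into $H^2$ and $\ker\phi^*=\{0\}$. Such a noise is nondegenerate on $\mathbb R^d$, with $r=2$, and $\sum\phi_k^2$ is bounded. The boundedness of $\sum|\nabla\phi_k|^2$ is not listed in Theorem 5.1 of [6], but it is a hypothesis of Corollary 4.5 there, on which that theorem rests.

We argue by contradiction. Define

$$\mathcal L_t=\{v\in H^1:\tau^*(v)\ge t\text{ a.s.}\},\qquad\mathcal C_t=\bigcap_{0<s<t}\overline{\mathcal L_s},$$

with closures taken in $H^1$. If the blow-up assertion fails, then $u_0\in\mathcal C_t$ for some $t$. We shall show that $\mathcal C_t$ is invariant under so many transformations that it contains a state excluded by Section 4.

5.2. *The support result.*

PROPOSITION 5.4. *Let $v\in\mathcal C_t$ and $0<s<t$. Let $f$ be smooth on $[0,s]\times\mathbb R^d$ and supported, in $x$, in a compact subset of $B$. The solution of (2.2) with datum $v$ and potential $f$ satisfies $u(s)\in\mathcal C_{t-s}$ a.s. on $\{\tau^*>s\}$.*

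PROOF. Fix $t'\in(s,t)$ and take $v_n\in\mathcal L_{t'}$ tending to $v$. By nondegeneracy there are finite sums $f_n=\sum_kh_{n,k}(\cdot)\phi_k$ tending to $f$ in $C^1([0,s];L^r+L^\infty)$. Let $u_n$ be the solution with datum $v_n$ and potential $f_n$.

By Girsanov's theorem, the law of $u_n$ is equivalent to the law of the solution with datum $v_n$ and no potential. The Markov property therefore gives $u_n(s)\in\mathcal L_{t'-s}$ a.s. We prove in Section 6.3 that

$$u_n(s)\to u(s)\quad\text{in }H^1,\text{ in probability on }\{\tau^*>s\}.\tag{5.1}$$

It remains to let $t'\uparrow t$. $\square$

5.3. *Construction of the potentials.*

PROPOSITION 5.5. *Let $\varphi,\theta$ be smooth real functions on $[0,1]\times\mathbb R^d$, supported in $x$ in a compact subset of $B$. Let $b$ solve*

$$\partial_sb+\nabla\varphi\cdot\nabla b+\tfrac12(\Delta\varphi)b=i\theta b.\tag{5.2}$$

*If $b(0)\in\mathcal C_t$, then $b(1)\in\mathcal C_t$.*

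PROOF. After reparametrizing $s$, we may assume that $\varphi$ vanishes at $s=0,1$. On $[0,\varepsilon]$ take

$$\Phi(t,x)=\frac{\varphi(t/\varepsilon,x)}{2\varepsilon},\qquad f=-\partial_t\Phi-|\nabla\Phi|^2-\frac{\theta(t/\varepsilon,x)}\varepsilon.$$

Let $u$ be the corresponding solution with datum $b(0)$, and put $a(s)=(e^{-i\Phi}u)(\varepsilon s)$. Then $a$ solves (5.2) with the additional terms $i\varepsilon(\Delta a+|a|^{2\sigma}a)\,ds-ia\circ dW(\varepsilon s)$. Stop when $\|a-b\|_{H^1}=1$. Below, $o(1)$ is uniform in $s$ and is understood in probability as $\varepsilon\to0$.

The transport terms cancel in $d\operatorname{Re}\int a\bar b$. The remaining drift and quadratic variation are $O(\varepsilon)$. Since $\|a\|=\|b\|$, we obtain $\|a-b\|=o(1)$, and by interpolation $\|a-b\|_{L^{2\sigma+2}}=o(1)$. The path of $b$ is compact in $H^1$, so $a-b$ also tends weakly to zero in $H^1$, uniformly when tested against expressions built from $b$.

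By (3.1) and (3.2),

$$H(a(s))=H(b(0))+\int_0^s\Big(-\tfrac14\mathcal S(\nabla\varphi)+\tfrac12\int\nabla\theta\cdot J\Big)ds'+o(1),$$

where the integrand is evaluated at $a$. The same identity, without error, holds for $b$. Subtract the two and expand the terms quadratic in the gradient. This gives

$$\|\nabla(a-b)(s)\|^2\le C\int_0^s\|\nabla(a-b)\|^2ds'+o(1).$$

By Gronwall's lemma, the stopping time is not reached with probability tending to one, and $u(\varepsilon)=a(1)\to b(1)$ in $H^1$. Proposition 5.4 now gives $b(1)\in\bigcap_\varepsilon\mathcal C_{t-\varepsilon}=\mathcal C_t$. $\square$

Take $\theta=0$ and $\nabla\varphi=-\nabla\psi_r(\cdot-x_0)$, where $B'=B(x_0,4r)$ has its closure in $B$. We call the resulting flow a *compression*. It preserves $\mathcal C_t$ and does not change $b$ outside $B'$. It satisfies

$$b(s,x_0+x)=e^{ds/2}b(0,x_0+e^sx)\qquad(|x|\le re^{-s}).\tag{5.3}$$

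Differentiating (5.2) and using $-I\le\nabla^2\psi\le I$, we also get

$$\|\nabla b(s)\|_{L^2(B')}\le e^s\big(\|\nabla b(0)\|_{L^2(B')}+Cr^{-1}\|b(0)\|_{L^2(B')}\big).\tag{5.4}$$

Compressions suffice in the supercritical case. In the critical case the profile must be reshaped, and the roughness of $u_0$ must be removed from it.

PROPOSITION 5.6. *Let $\sigma=2/d$ and $B=\mathbb R^d$. The set $\mathcal C_t$ is invariant under the maps $D_Av=(\det A)^{-1/2}v(A^{-1}\cdot)$, for $A$ positive and diagonal, and under $e^{i\Delta}$. If $u_0\in\mathcal C_t$ and $\|u_0\|>\mu\|Q\|$, then $\mathcal C_t$ contains functions $v$ of mass $M(u_0)$ with $\|\nabla(v-\mu Q)\|$ arbitrarily small.*

PROOF. Use (5.2) with $\varphi=\frac12(\log A)x\cdot x$, cut off at radius $R$. The resulting maps are uniformly bounded on $H^1$. They agree with $D_A$ on any given compactly supported function once $R$ is large, so they converge strongly to $D_A$. Invariance under $e^{i\Delta}$ is proved in Section 6.4.

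Next, the maps (5.2) supported in a ball $B_R$ have dense orbits on the spheres of $L^2(B_R)$. This is Moser's argument, as used in [3]. The maps are unitary and include multiplication by phases. It therefore suffices to join $\sqrt{\rho_0}$ approximately to $\sqrt{\rho_1}$, for smooth positive densities of equal mass on $\overline{B_R}$.

Put $\rho_s=(1-s)\rho_0+s\rho_1$ and solve $\operatorname{div}(\rho_s\nabla\varphi)=\rho_0-\rho_1$ with Neumann conditions. Then $\sqrt{\rho_s}$ solves (5.2) with $\theta=0$. Trajectories starting in a compact subset of $B_R$ remain in a compact subset. Cutting off $\varphi$ near the boundary thus causes an arbitrarily small $L^2$ error.

Now fix $\eta>0$. Choose $r\ge1$ and $Q^r\in C_c^\infty(B_r)$ with $\mu\|Q-Q^r\|_{H^1}\le\eta$ and $\mu\|Q^r\|<\|u_0\|$. Choose $\Psi\in C_c^\infty$ of mass $M(u_0)$, equal to $\mu Q^r$ on $B_{4r}$. For large $R$ there is a function $v_0$ of mass $M(u_0)$, equal to $u_0$ outside $B_R$, with $\|v_0-e^{-i\Delta}\Psi\|_{H^1}\le\eta$. To obtain it, add the tail of $u_0$ to a normalized truncation of $e^{-i\Delta}\Psi$.

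By the density just proved, $\mathcal C_t$ contains $v_0+z$, with $z$ supported in $\overline{B_R}$ and $\|z\|$ as small as we wish. The kernel of $e^{i\Delta}$ is smooth, so $\|e^{i\Delta}z\|_{H^1(B_{4r})}\le C(r,R)\|z\|$. Hence $\mathcal C_t$ contains a function $v_1$ of mass $M(u_0)$ with $\|v_1-\mu Q^r\|_{H^1(B_{4r})}\le2\eta$.

Compress $v_1$ for a time $s$, with $x_0=0$, and then apply $D_{e^sI}$. This linear operation fixes $Q^r$, by (5.3). By (5.4), it sends $v_1-\mu Q^r$ to a function whose gradient has norm at most $C\eta+e^{-s}\|\nabla v_1\|$. Take $s$ large. $\square$

5.4. *Proofs of Theorems 5.1 and 5.2.* Suppose that $u_0\in\mathcal C_t$, and put $T=\min(1,t/2)$ and $\bar M=M(u_0)+1$.

In the supercritical case, choose $x_0$ and $r$ so that $\overline{B(x_0,4r)}\subset B$ and $u_0\not\equiv0$ on $B(x_0,r)$. By (5.3) and (5.4), the compression of $u_0$ satisfies

$$\|\nabla b(s)\|\le Ce^s,\qquad H(b(s))\le Ce^{2s}-ce^{d\sigma s}.$$

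Since $d\sigma>2$, for large $s$ Theorem 4.1 gives $\mathbb P(\tau^*\le T)>0$ throughout a neighborhood of $b(s)$. This contradicts $b(s)\in\mathcal C_t$.

In the critical case with $\|u_0\|>\|Q\|$, choose $\mu\in(1,\mu_0]$ with $\mu\|Q\|<\|u_0\|$. By Proposition 5.6 and a dilation, $\mathcal C_t$ contains a point having a neighborhood on which Theorem 4.3 applies. This is the same contradiction.

Finally, if $\|u_0\|<\|Q\|$, Weinstein's inequality [18] gives $H\ge cK$. By (3.1), $\mathbb P(\tau(K_*)\le t)\le C(1+t)/K_*$, so the solution is global. $\square$

**6. Proofs of technical results.**

6.1. *Proof of Proposition 3.1.* Put $d_*=d$ if $\sigma(d-1)\le2$, and $d_*=d-1$ otherwise. In both cases $\sigma d_*>2$. For each small $\delta>0$ we construct $X$ for which the drift of $G$ is at most

$$(4+C_d\delta)K-(d_*-C_d\delta)\int p+C,\tag{6.1}$$

where $C_d$ depends only on $d$. Since $\int p=2\sigma K-4\sigma H$, this proves (3.3) when $\delta$ is small.

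*The case $\sigma(d-1)\le2$.* For a coordinate $x_i$, let $n$ and $j$ be the integrals of $\rho$ and $J_i$ over the other variables, and let $N=\int_{-\infty}^{x_i}n$. Let $g_\theta$ be the $L^2$ projection of $N/\theta$ onto the convex set $\{g\in N/\theta+L^2:g'\le1\}$. Put

$$X_i(x_i)=\frac1L\int_{\theta_0}^{\theta_1}g_\theta\,\frac{d\theta}\theta,\qquad L=\log(\theta_1/\theta_0)>1.$$

Lemmas 2.1–2.3 and (2.8) of [12] state that

$$0\le X_i\le M/\theta_0,\qquad0\le X_i'\le1,\qquad X_i'=1\text{ on }\{n\ge\theta_1\},\qquad\int|X_i''n'|\le\frac CL\|(\sqrt n)'\|^2.$$

They also bound $X_i'$ in $H^1(\mathbb R)$ in terms of $\theta_0$, $\theta_1$ and $\|\sqrt n\|_{H^1}$. Note that $\|(\sqrt n)'\|^2\le K$.

The Gagliardo–Nirenberg inequality on the slices $x_i=\text{const}$ gives $\int_{\{n\le\theta_1\}}p\le C\theta_1^\sigma(K+M)$. Thus $\mathcal S(X)$ is bounded by (6.1) when $\theta_1$ is small and $L$ is large.

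The functions $j$ and $n'$ are continuous in time with values in $L^2(\mathbb R)$, and $\partial_tN=-j$. Projections onto a convex set are monotone and 1-Lipschitz. Hence $X_i$ is Lipschitz in time in $L^2$, and

$$\int\big(X_i(t+h)-X_i(t)\big)\,j(t+h)\le o(h)$$

uniformly before $\tau(K_*)$. On a partition of time, each increment of $G$ is the sum of these terms and an increment with frozen field. Identity (3.2) applies to the latter, by mollification of $X$. Letting the mesh tend to zero proves the claim.

*The case $\sigma(d-1)>2$.* Here $d\ge2$ and $1<2s_c<2$. Fix $a$, $a'$ and $N$ such that

$$2s_c<a,\qquad\vartheta a<a'<2,\qquad\text{where }\vartheta=1+(d+2)/N.$$

We shall choose, in this order, $\delta$, a large $L$, a large integer $n$, a small $\lambda$, and a large $S$. Only $S$ depends on $K_*$. Except in Step 4, constants do not depend on $n$, $\lambda$ or $S$. The time $t$ is fixed, and a dot denotes differentiation in the scale variable $s\in[0,S]$.

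STEP 1. *Elementary fields.* Put $\ell=e^{-s}$, $\kappa(z)=(1+|z|^2/N)^{-N/2}$, $\kappa_s=\kappa(\cdot/\ell)$, and

$$m_s=\kappa_s*\rho,\qquad Y_s=-\ell^2\nabla\log m_s,\qquad\nu_s=-\dot m_s/m_s\ge0.$$

For $j\ge1$ we have $|\nabla^j\kappa|\le C\kappa/(1+|z|)$, and therefore $|\nabla^j\log m_s|\le C\ell^{-j}$.

Let $\langle\cdot\rangle$ denote the mean for the probability measure $\kappa_s(x-y)\rho(y)\,dy/m_s(x)$. With $z=(x-y)/\ell$ and $\alpha=(1+|z|^2/N)^{-1}$, differentiation gives $\nu_s=\langle\alpha|z|^2\rangle$ and

$$I-DY_s=\frac1N\big\langle\alpha|z|^2I+2\alpha^2z\otimes z\big\rangle+\operatorname{Cov}(\alpha z).$$

Consequently

$$I-DY_s\ge0,\qquad\operatorname{tr}(I-DY_s)\le\vartheta\nu_s.\tag{6.2}$$

The number $\nu_s(x)$ measures the dimension of the mass around $x$ at scale $\ell$. To select the scales at which it is at most $a$ on average, set

$$Z_s=\frac{\bar M^\lambda}{\lambda a}+\int_0^s(m_{s'}e^{as'})^\lambda ds',\qquad\gamma_s=\dot Z_s/Z_s.$$

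Then $\gamma_0\le\lambda a$ and $\dot\gamma=\gamma(\lambda(a-\nu)-\gamma)$. It follows that

$$0<\gamma\le\lambda a,\qquad\lambda\gamma\nu\le\lambda a\gamma-\dot\gamma.\tag{6.3}$$

STEP 2. *A matrix equation in the scale.* Choose a smooth $\Phi\ge0$ on $\mathbb R$ such that

$$\Phi(1)=0,\quad\Phi(0)=1,\quad(y-1)\Phi'(y)>0\ \text{ for }y\ne1,\quad\min(\Phi(-\delta),\Phi(1+\delta))>d+1.$$

Choose a smooth $\pi:\mathbb R\to[0,1]$ that vanishes near $1$ and equals $1$ outside $[1-\delta,1+\delta]$. For a symmetric matrix $A$, let $\chi(A)\in[0,1]$ be a smooth function of $\operatorname{tr}\pi(A)$, equal to $0$ when this trace is at most $a'$, and to $1$ when it is at least $2$. Put $F(A)=-\chi(A)(\pi/\Phi')(A)$. At each $x$, solve

$$\dot A_s=\lambda\gamma_s\operatorname{sym}\big(F(A_s)DY_s\big),\qquad A_0=0.$$

By (6.2) and (6.3),

$$\frac d{ds}\operatorname{tr}\Phi(A)=-\lambda\gamma\chi\operatorname{tr}\big(\pi(A)DY\big)\le-\lambda\gamma\chi(a'-\vartheta\nu)\le-\lambda\gamma\chi(a'-\vartheta a)-\vartheta\chi\dot\gamma.$$

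As long as $|A|\le2$, we have $|\dot\chi|\le C\lambda\gamma\chi$, and so $\gamma|\dot\chi|\le C\lambda^2\gamma\chi$. For small $\lambda$ this gives

$$\frac d{ds}\big(\operatorname{tr}\Phi(A)+\vartheta\chi\gamma\big)\le-\tfrac12(a'-\vartheta a)\lambda\gamma\chi.$$

The quantity on the left is initially at most $d+1$. Hence $A$ exists on $[0,S]$ and

$$-\delta I\le A_s\le(1+\delta)I,\qquad\int_0^S\lambda\gamma\chi\,ds\le C_0:=\frac{2(d+1)}{a'-\vartheta a}.$$

If $\chi(A)<1$, at most one eigenvalue of $A$ lies outside $[1-\delta,1+\delta]$. In all cases, therefore,

$$\operatorname{tr}A_s\ge(d-1)(1-\chi(A_s))-d\delta.\tag{6.4}$$

STEP 3. *The multiplier.* Put $L=C_0/\delta$ and

$$b_s=(Z_s/Z_0)^{-\lambda/L},\qquad w_s=\lambda\gamma_sb_s=-L\dot b_s,\qquad X=\int_0^Sw_sF(A_s)Y_s\,ds.$$

Then $w\le2\lambda^2$, $\int_0^S w\,ds\le L$ and $|X|\le CL$. Let $B_s=w_sF(A_s)DY_s$ and

$$\tilde A_s=\int_0^s\operatorname{sym}B_{s'}\,ds'=b_sA_s+\int_0^sA_{s'}(-\dot b_{s'})\,ds'.$$

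This is a convex combination of values of $A$. Since $\int\chi(-\dot b)\,ds\le C_0/L=\delta$, (6.4) gives

$$\tilde A_s\le(1+\delta)I,\qquad\operatorname{tr}\tilde A_S\ge(d-1)(1-b_S)-2d\delta.\tag{6.5}$$

Let $\|\cdot\|_\rho$ be the norm of $L^2(\rho\,dx)$, and put $g^*=\sup_s\kappa_s*(\rho|g|)/m_s$. The kernel is radial and decreasing, so Besicovitch's maximal theorem gives $\|g^*\|_\rho\le C\|g\|_\rho$. Define $v=J/\rho$ and $h=\nabla\rho/\rho$. Then

$$\Theta=\rho(v\otimes v+h\otimes h),\qquad\|v\|_\rho^2+\|h\|_\rho^2=4K.$$

The continuity equation gives $|\partial_t\nabla^j\log m_s|\le C\ell^{-j-1}v^*$.

We now differentiate the formulas for $Z$, $\gamma$ and $b$, and the equation for $A$. Each derivative of $\log Z$ or $\log\gamma$ carries a factor $\lambda$. In the equation for $A$, the Gronwall rate $C\lambda^2$ is smaller than the growth rate $1$ of $\ell^{-1}$. We obtain $|\nabla\log w|\le C\lambda/\ell$ and

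$$|\nabla^j(wF(A))|\le C\lambda w\ell^{-j}\quad(j=1,2),\qquad|\partial_t(wF(A))|\le C\lambda w\ell^{-1}v^*.\tag{6.6}$$

In particular, $\operatorname{sym}DX=\tilde A_S+O(\lambda L)$.

The drift of $G$ is $\mathcal S(X)+\int\partial_tX\cdot J$. To justify this, apply (3.2) and the product rule to a spatial truncation of $X$, and then remove the truncation. This is possible because $X\in W^{2,\infty}$ for fixed $S$ and $|\partial_tX|\le CLv^*$.

STEP 4. *The nonlinear term.* Let $E=\{x:b_S(x)\ge\delta\}$. By (6.5), for small $\lambda$,

$$-\int p\operatorname{div}X\le-(d-1-C_d\delta)\int p+d\int_Ep.$$

On $E$, $Z_S$ is bounded independently of $S$. Since $m_s$ decreases in $s$, so is $m_se^{as}$. Thus $\int_{B(x,r)}\rho\le Cr^a$ for $x\in E$ and $e^{-S}\le r\le1$. If $\mathcal M$ denotes the Hardy–Littlewood maximal operator, then for almost every $x\in E$ and all these $r$,

$$|u(x)|\le C_1r^{(a-d)/2}+Cr\,\mathcal M(\nabla u)(x).$$

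Choose $r$ so that the first term equals $|u(x)|/2$. This gives $|u|^{2+4/(d-a)}\le C\mathcal M(\nabla u)^2$ wherever $2C_1\le|u|\le2C_1e^{S(d-a)/2}$ on $E$.

The inequality $a>2s_c$ means that $2+4/(d-a)>2\sigma+2$. Hence, for any $\varepsilon>0$, we have $p\le\varepsilon\mathcal M(\nabla u)^2+C_\varepsilon\rho$ on the part of $E$ where $|u|\le2C_1e^{S(d-a)/2}$. The remaining part contributes at most $1$ if $S$ is large in terms of $K_*$, by the subcritical Sobolev embedding. We conclude that $\int_Ep\le\delta K+C$.

STEP 5. *Comparison with a martingale.* Translate the dyadic grids $\mathcal G_i$, of side $2^{-i}$ with $i\ge-n$, by a vector uniformly distributed in $[0,2^n]^d$. Let $E_i$ be the conditional expectation on $\mathcal G_i$ for the measure $\rho\,dx$. Let $i(s)=\lfloor s/\log2\rfloor$. For $g\in L^2(\rho\,dx)$ put

$$g_s=E_{i(s)+n}g,\qquad e_s=g_s-E_{i(s)-n}g,$$

$$\mathcal E_s[g]=\max_{j=1,2}\frac{\ell^j}{m_s}\big|(\nabla^j\kappa_s)*(\rho g)-\nabla^jm_s\otimes g_s\big|.$$

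We claim that, on average over the translation,

$$\int_0^S\!\!\int w_s\mathcal E_s[g]^2\rho\,dx\,ds\le C(L2^{-n}+n\lambda^2)\|g\|_\rho^2.\tag{6.7}$$

Replacing $g$ by $g_s$ in the convolution costs $C2^{-n}g^*$, because the kernel is smooth on the cubes of $\mathcal G_{i(s)+n}$. It remains to integrate $g_s(y)-g_s(x)$ against the kernel.

Let $P$ be the cube of $\mathcal G_{i(s)-n}$ containing $x$. For $y\in P$, this difference equals $e_s(y)-e_s(x)$. For $y\notin P$, the bound on $\nabla^j\kappa$ gains the factor $\varpi_s(x)=(1+\operatorname{dist}(x,\partial P)/\ell)^{-1}$. Therefore

$$\mathcal E_s[g]\le C\big(2^{-n}g^*+\varpi_s(g^*+|g_s|)+e_s^*+|e_s|\big).$$

The function $w_s\varpi_s^2$ varies by a bounded factor on each fine cube. Jensen's inequality thus gives $\int w_s\varpi_s^2|g_s|^2\rho\le C\int w_s\varpi_s^2|g|^2\rho$. The average of $\varpi_s(x)^2$ over translations is at most $C2^{-n}$. Finally, orthogonality gives $\int\|e_s\|_\rho^2\,ds\le2n\|g\|_\rho^2$. These three facts prove (6.7).

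Fix a grid for which (6.7), with a larger constant, holds for both $v$ and $h$. The field $X$ does not depend on this choice. By the Cauchy–Schwarz inequality, taking $n$ large and then $\lambda$ small,

$$\int_0^S\!\!\int w_s\big(\mathcal E_s[v]\,|v|+\mathcal E_s[h]\,|h|\big)\rho\,dx\,ds\le\varepsilon K\tag{6.8}$$

for any prescribed $\varepsilon>0$.

STEP 6. *The kinetic terms.* Since $\partial_tm_s=-\operatorname{div}\kappa_s*(\rho v)$, the definition of $\mathcal E_s$ gives

$$\partial_tY_s=-DY_s\,v_s+O(\mathcal E_s[v]).$$

By (6.6) and (6.8), up to an error at most $\delta K$,

$$\int DX:\Theta+\int\partial_tX\cdot J=\int\tilde A_Sh\cdot h\,\rho+\int_0^S\!\!\int B_s(v-v_s)\cdot v\,\rho\,dx\,ds.$$

The first term is at most $(1+\delta)\|h\|_\rho^2$.

In the second term, replace $B_s$ by $\bar B_s=E_{i(s)+n}B_s$. We have $|B_s-\bar B_s|\le C2^{-n}w_s$, so by Doob's inequality this costs at most $CL2^{-n}K$. Put $\xi_i=E_iv-E_{i-1}v$. Since $\bar B_s$ is constant on the cubes of $\mathcal G_{i(s)+n}$, martingale orthogonality turns the resulting term into

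$$\sum_i\int\Big(\int_{\{s\le S:\ i(s)+n<i\}}\bar B_s\,ds\Big)\xi_i\cdot\xi_i\,\rho\,dx.$$

Each inner integral runs over an initial interval of scales. By (6.5), its symmetric part is at most $(1+\delta+CL2^{-n})I$. The sum is therefore at most $(1+2\delta)\|v\|_\rho^2$. Altogether,

$$\int DX:\Theta+\int\partial_tX\cdot J\le(4+10\delta)K.$$

STEP 7. *The term containing $\nabla\rho$.* Put $V=h^*+\sup_s|h_s|$, so that $\|V\|_\rho\le C\|h\|_\rho$. Since $\nabla\rho=\rho h$,

$$\ell^j|\nabla^jm_s|/m_s\le C\min(1,\ell V)\quad(j=1,2),$$

$$\ell^2|\nabla^3m_s|/m_s\le C\min\big(\ell^{-1},\ \ell V^2+\mathcal E_s[h]\big).$$

Expanding $\nabla^3\log m_s$, we obtain

$$|Y_s|\le C\ell^2V,\qquad|DY_s|\le C\ell V,\qquad|\nabla^2Y_s|\le C\min(\ell^{-1},\ell V^2)+C\mathcal E_s[h].$$

Now $\int\min(\ell^{-1},\ell V^2)\,ds\le2V$ and $w\le2\lambda^2$. With (6.6), this gives

$$|\nabla\operatorname{div}X|\le C(\lambda L+\lambda^2)V+C\int_0^Sw_s\mathcal E_s[h]\,ds.$$

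By (6.8), $\int|\nabla\operatorname{div}X||\nabla\rho|\le\delta K$. Steps 4, 6 and 7 together prove (6.1). $\square$

6.2. *Proof of Theorem 4.3.* Let $\alpha>0$ be small, depending only on $d$, and define $\mu_0$ by $\mu_0^2\|Q\|^2=\|Q\|^2+\alpha$. We shall choose a large $R$, a small $T_0\le\min(1,T)$, then $\lambda$, and finally $\varepsilon$. Constants may depend on $d$, $\bar M$ and the noise, but not on these four parameters or on $K_*$.

STEP 1. *Location of the mass.* Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_4$ and supported in $B_5$. Let $\mathcal T$ consist of the functions

$$\chi(x/R),\qquad\frac{x_i}R\chi(x/R),\qquad\chi\big(4(x-y)/R\big)\quad\text{for }y\in\tfrac Rd\mathbb Z^d,\ |y|\ge\tfrac52R.$$

Their supports have bounded overlap, and their Hessians vanish on $B_R$. Put

$$\Xi(t)=\sup_{g\in\mathcal T}\Big|\int g\rho-\|Q\|^2g(0)\Big|.$$

By the Gagliardo–Nirenberg inequality, $\|u_0-\mu Q_\lambda\|_{L^q}\to0$ as $\varepsilon\to0$. Also $H(\mu Q_\lambda)=\lambda^{-2}H(\mu Q)<0$. For any given $\Lambda$ we can therefore arrange that

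$$\Xi(0)\le2\alpha,\qquad\|J(0)\|_{L^1}\le1,\qquad H(u_0)\le-\Lambda.$$

Let $\tau$ be the minimum of $T_0$, $\tau(K_*)$ and the first time at which $\Xi=3\alpha$.

We use the following result of Hmidi and Keraani [10]. If $(v_n)$ is bounded in $H^1$, $\|\nabla v_n\|=1$ and $\limsup H(v_n)\le0$, then some subsequence, suitably translated, has a weak limit of mass at least $\|Q\|^2$. By scaling and contradiction, there is $A=A(\alpha,\bar M)\ge1$ with the following property. Whenever

$$K\ge64A^2\quad\text{and}\quad H\le K/A,\tag{6.9}$$

some ball $B(x_b,\ell_b)$, with $\ell_b=A/\sqrt K$, carries mass greater than $\|Q\|^2-\alpha$. We select $x_b$ measurably from a countable dense set.

Suppose that (6.9) holds before $\tau$. The last functions of $\mathcal T$ force $|x_b|<3R$. The first ones then give $|x_b|\le R/2$, for $\alpha$ small and $R$ large. Moreover, each ball of radius $5$ carries at most $4\alpha$ of the mass lying outside $B(x_b,\ell_b)$.

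Put $\omega=\min(1,|x-x_b|)$ and $\mathcal D=\int\omega^2|\nabla u|^2$. Cover $\{|x-x_b|\ge2\ell_b\}$ by balls $B(x,\omega(x)/4)$ with bounded overlap, and apply the Gagliardo–Nirenberg inequality on each. On the remaining ball use $\int|u|^q\le CK$. This gives

$$\int\omega^2|u|^q\le C_d\alpha^{2/d}\mathcal D+C.\tag{6.10}$$

When (6.9) fails we put $\mathcal D=K$; in that case $K\le C(1+H_+)$. In both cases,

$$|\mathcal S(\nabla g)|\le CR^{-2}(1+\mathcal D)\quad(g\in\mathcal T),\qquad\sum_k\Big(\int J\cdot\nabla\phi_k\Big)^2\le C\Big(\Big|\int J\Big|^2+\mathcal D\Big).\tag{6.11}$$

For the second bound under (6.9), subtract $\nabla\phi_k(x_b)$ and use (2.1) and (4.1).

STEP 2. *A variance with adapted centers.* Let $\ell$ range over the powers of $2$ in $[K_*^{-1/2},1]$. Put $g_\ell(z)=\int\psi_\ell(x-z)\rho\,dx$ and

$$\mathcal V=-\frac1\beta\sum_\ell\ell^2\log\Big(\frac1{|B_R|}\int_{B_R}e^{-\beta g_\ell(z)}dz\Big).$$

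Then $0\le\mathcal V\le C$ for every $\beta>0$. Let $\pi_\ell$ be the probability measure on $B_R$ proportional to $e^{-\beta g_\ell}dz$. We have $G:=\partial_t\mathcal V=\int X\cdot J$, where $X=\sum\ell^2\int\nabla\psi_\ell(\cdot-z)\,d\pi_\ell$ is bounded by $C$.

Differentiating $\pi_\ell$ in time contributes $-\beta\ell^2$ times the variance of $\partial_tg_\ell$, which is nonpositive. The drift of $G$ is thus at most $\sum\ell^2\int\mathcal S(\nabla\psi_\ell(\cdot-z))\,d\pi_\ell$. Since $4K-d\int p=8H$,

$$\mathcal S(\nabla\psi_\ell(\cdot-z))\le8H-4\int_{|x-z|\ge4\ell}|\nabla u|^2+C_d\int_{|x-z|\ge\ell}|u|^q+\frac{C_d}{\ell^2}\int_{\ell\le|x-z|\le4\ell}\rho.\tag{6.12}$$

For any $z$, Hölder's inequality bounds $\ell^2$ times the last two terms by $C\ell^2K+C(\ell^2K)^{2/q}$. The sum of these bounds is at most $C(1+K)$. Under (6.9), their sum over $\ell<8\ell_b$ is at most $C$.

Suppose now that (6.9) holds and $\ell\ge8\ell_b$. By Step 1, the values of $g_\ell$ on $\{|z-x_b|\ge\ell/2\}$ exceed those on $\{|z-x_b|\le\ell/8\}$ by at least $c\ell^2$. Choose $\beta$, depending on $R$ and $K_*$, so large that the first set has $\pi_\ell$-measure at most $1/(2+K_*)$. Its total contribution is then bounded by $C$.

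For $|z-x_b|\le\ell/2$, multiply (6.12) by $\ell^2$ and sum over $\ell\ge8\ell_b$. The gradient terms contribute at most $-c_d\mathcal D+C$, and the mass terms at most $C$. The nonlinear terms contribute at most $C_d\int\omega^2|u|^q$, which (6.10) absorbs when $\alpha$ is small. With $\varsigma=\sum\ell^2\in[1,2]$, we obtain in all cases

$$dG\le\big(8\varsigma H+CH_+-c\mathcal D+C\big)dt-2\int\rho X\cdot\nabla dW.\tag{6.13}$$

STEP 3. *Conclusion.* Put $I(t)=\int_0^t\mathcal D$. The martingale parts of $G$, of $\int J$ and of all the $\int\nabla g\cdot J$, $g\in\mathcal T$, have total quadratic variation at most $CT_0$. For small $T_0$, they are all bounded by $1$ on $[0,\tau]$ with probability at least $3/4$.

By (3.1), (6.11) and the exponential martingale bound, there is an event of probability at least $1/2$ on which, in addition, $H\le-\Lambda+C+I$ on $[0,\tau]$. For large $\Lambda$ this gives $H\le-\Lambda/2+I$ and $H_+\le I$.

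On this event, for small $T_0$, (6.13) gives $G(t)\le C-4\Lambda t-\frac c2I(t)$. Integrating once more,

$$0\le\mathcal V(\tau)\le C-2\Lambda\tau^2-\frac c2\int_0^\tau I.$$

Thus $\int_0^\tau I\le C$, and $\tau<T_0$ if $\Lambda$ is large. Integrating (3.2) twice with $X=\nabla g$ and using (6.11), we find

$$\Xi(\tau)\le2\alpha+CT_0+CR^{-2}<3\alpha.$$

Hence $\tau=\tau(K_*)$. We have shown that $\mathbb P(\tau(K_*)\le T)\ge1/2$ for every large $K_*$, which proves the theorem. $\square$

6.3. *Proof of (5.1).* Stop when $\|u\|_{H^1}\ge R$ or $\|u_n-u\|_{H^1}\ge1$. Before this time, the difference of the nonlinear terms is bounded in $L^{(2\sigma+2)'}$ by $C_R\|u_n-u\|_{L^{2\sigma+2}}$. Also, $(f_n-f)u_n\to0$ uniformly in $L^2+L^{b'}$, where $b=2r/(r-1)<2d/(d-2)_+$. The Strichartz estimates, applied on finitely many short intervals, give $\mathbb E\sup\|u_n-u\|^2\to0$. By interpolation, convergence also holds in $L^b$ and $L^{2\sigma+2}$.

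Now compare (3.1) for $u_n$ and $u$. The drifts and the potential terms converge. The martingale integrands converge in $\ell^2$. Indeed, $\nabla(u_n-u)$ tends weakly to zero, and by (2.1) the map $g\mapsto(\int\bar u\,g\cdot\nabla\phi_k)_k$ is Hilbert–Schmidt on $L^2$, hence compact. Therefore $K(u_n)-K(u)\to0$ uniformly, in probability.

The path of $u$ is compact in $H^1$, so weak convergence and convergence of the norms give $\sup\|u_n-u\|_{H^1}\to0$ in probability. The second stopping condition is thus met with probability tending to zero. Let $R\to\infty$. $\square$

6.4. *Invariance under $e^{i\Delta}$.* Let $v\in\mathcal C_t$, and write $D=D_A$ with $A=\operatorname{diag}(\varepsilon,1,\dots,1)$. We construct a solution $u$, with datum $Dv$ and a potential allowed in Proposition 5.4, such that

$$D^{-1}u(\varepsilon^2)\to e^{i\partial_1^2}v\quad\text{in }H^1,\text{ in probability}.$$

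Proposition 5.4 and invariance under $D^{\pm1}$ then give $e^{i\partial_1^2}v\in\mathcal C_t$. The other coordinates are treated in the same way.

If $d=1$, take smooth functions $g_\varepsilon$, compactly supported in $x$, tending to $|e^{is\Delta}v|^4$ in $C([0,1];H^1)$. Use the potential $\varepsilon^{-2}g_\varepsilon(t/\varepsilon^2,x/\varepsilon)$. The function $D^{-1}u(\varepsilon^2s)$ solves (2.2) with potential $g_\varepsilon$ and noise coefficients $\varepsilon\phi_k(\varepsilon x)$. In the limiting equation the potential cancels the nonlinearity along $e^{is\Delta}v$. Since $H^1(\mathbb R)$ is an algebra, Gronwall's lemma gives the required convergence.

If $d\ge2$, use no potential and put $U(t)=e^{it\Delta}Dv$. Then $D^{-1}U(\varepsilon^2)\to e^{i\partial_1^2}v$ in $H^1$. By scaling and Sobolev's inequality,

$$\|U\|^q_{L^q((0,\varepsilon^2)\times\mathbb R^d)}\le C\varepsilon^{2-2/d}\le C\varepsilon.$$

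Put $\eta=\varepsilon^{1/(2q)}$, and stop when $\|u\|_{L^q_{t,x}}$ reaches $\eta$. Let $\mathcal N$ be the norm of $L^\infty_tL^2_x\cap L^q_{t,x}$ on the stopped interval. The Strichartz estimates, applied to $u$ and to each derivative separately, give

$$\mathbb E\,\mathcal N(u-U)^2\le C(\eta^{2q-2}+\varepsilon^2)=o(\eta^2),$$

$$\mathbb E\,\mathcal N(\partial_j(u-U))^2\le C(\eta^{8/d}+\varepsilon^2)(1+\|\partial_jDv\|^2).$$

With probability tending to one, the solution neither stops nor blows up before $\varepsilon^2$. The only derivative of $Dv$ that grows is $\partial_1Dv$, of size $\varepsilon^{-1}$, and $D^{-1}$ multiplies the norm of that derivative by $\varepsilon$. Hence $D^{-1}(u-U)(\varepsilon^2)\to0$ in $H^1$, in probability. $\square$
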